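# Private Learning of Gaussian Mixtures with Optimal Sample Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kamath, Sheffet, Singhal and Ullman privately learn the parameters of a mixture of $k$ Gaussians whose means are about $\sqrt k$ standard deviations apart. Their algorithm needs a priori parameter bounds, and its sample complexity contains a term of order $k^{9}d^{3/2}$. We determine the sample complexity of this problem up to logarithmic factors, with no parameter bounds and only logarithmic separation. We also give a polynomial-time algorithm for separation about $k^{1/4}$ whose sample complexity is optimal up to one further factor $\log(1/\delta)$. Finally, we determine the sample complexity of private density estimation for arbitrary Gaussian mixtures, closing the gap left by Ashtiani, Majid and Narayanan.

## 1. Introduction

Let $P=\sum_{i=1}^k w_iG_i$, where $G_i=N(\mu_i,\Sigma_i)$ is a Gaussian on $\mathbb R^d$, and put $\sigma_i=\|\Sigma_i\|^{1/2}$. All covariances are nonsingular. The learner knows $k$ and a lower bound $w\le\min_i w_i$. It **$\alpha$-learns** $P$ if, up to a permutation, its output satisfies
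$$\mathrm{TV}(\hat G_i,G_i)\le\alpha,\qquad |\hat w_i-w_i|\le\alpha w_i\qquad\text{for all }i.$$
"Private" means $(\varepsilon,\delta)$-differentially private under replacement of one sample, on all inputs. Throughout, $\alpha,\beta,\varepsilon,\delta\in(0,1/2)$, and
$$\Lambda=\log\frac{dk\log(1/\delta)}{w\alpha\beta\varepsilon},\qquad 
N^*=\frac1w\left(\frac{d^2}{\alpha^2}+\frac{d^2}{\alpha\varepsilon}+\frac{\log(1/\delta)}{\varepsilon}\right).$$
The notation $\tilde O$ hides powers of $\Lambda$. It does not hide powers of $\log(1/\delta)$. For density estimation, take $w=1/k$ in $\Lambda$.

### Previous results

**Parameter learning.** The main theorem of Kamath, Sheffet, Singhal and Ullman [KSSU19] assumes
$$\|\mu_i-\mu_j\|\gtrsim(\sigma_i+\sigma_j)\left(\sqrt{k\log (nk/\beta)}+w_i^{-1/2}+w_j^{-1/2}\right).$$
It also assumes known bounds on the means and covariances, and that the covariances are not too flat. It uses
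$$\frac{d^2}{\alpha^2w}+\frac{d^2}{\alpha\varepsilon w}+\frac{k^{9.06}d^{3/2}}{\varepsilon w}$$
samples, times polylogarithmic factors that include $1/\delta$ and the parameter range.

Cohen et al. [CKMST21] and Tsfadia et al. [TCKMS22] privatize any clustering algorithm, at the price of a $\sqrt{\log n}$ term in the separation. At that separation, the number of non-private runs they aggregate grows polynomially with $d$ and $k$. Chen et al. [CCd+23] treat uniform mixtures with identity covariances at separation $\sqrt t\,k^{1/t}$, using $k^{O(1)}d^{O(t)}$ samples. Arbas, Ashtiani and Liaw [AAL23] remove the boundedness assumptions by a reduction with polynomial overhead.

**Density estimation.** Without separation, the best known bound is due to Ashtiani, Majid and Narayanan [AMN24]:
$$\tilde O\left(\frac{kd^2}{\alpha^2}+\frac{kd^2+k^{1.5}d^{1.75}\log^{0.5}(1/\delta)+k^{1.5}\log^{1.5}(1/\delta)}{\alpha\varepsilon}+\frac{k^2d}{\alpha}\right).$$
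They obtain tight bounds when $d=1$ or $d\ge k^2\log^2(1/\delta)$. In the agnostic setting, [AAL24] use $\tilde O(k^2d^4\log(1/\delta)/(\alpha^2\varepsilon))$ samples. The recent general reductions of [AAB+26] give bounds at least quadratic in $kd^2$.

### New results

**Theorem 1 (optimal parameter learning).** There are a constant $C$ and a private algorithm that uses $\tilde O(N^*)$ samples and, with probability $1-\beta$, $\alpha$-learns every mixture satisfying
$$\|\mu_i-\mu_j\|\ge C\sqrt\Lambda\,(\sigma_i+\sigma_j)\qquad(i\ne j).\tag{1}$$

The bound $N^*$ is optimal up to logarithmic factors however large the separation is (Section 9). When $\Lambda=O(\log k)$, the separation is optimal too: separation $o(\sqrt{\log k})$ requires superpolynomially many samples even without privacy [RV17].

**Theorem 2 (polynomial time).** For each fixed integer $t\ge1$ there are a constant $C_t$ and a private polynomial-time algorithm that uses
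$$\tilde O_t\left(N^*+\frac{d^t\log(1/\delta)}{\varepsilon w}\right)$$
samples and, with probability $1-\beta$, $\alpha$-learns every mixture satisfying
$$\|\mu_i-\mu_j\|\ge C_t\left[\sigma_i\big(w_i^{-1/(2t)}+\sqrt\Lambda\big)+\sigma_j\big(w_j^{-1/(2t)}+\sqrt\Lambda\big)\right]\qquad(i\neq j).$$

For $t=1$ the sample size is $\tilde O(N^*)$ whenever $\log(1/\delta)\le d/\alpha$. For $t=2$ it is always within a factor $\tilde O(\log(1/\delta))$ of optimal. Thus $t=2$ removes the $k^{9.06}d^{3/2}$ term and the boundedness and flatness assumptions from [KSSU19]. For equal weights it also lowers the separation from $\sqrt k$ to $k^{1/4}$.

**Theorem 3 (optimal density estimation).** There is a private algorithm that takes
$$\tilde O\left(\frac{kd^2}{\alpha^2}+\frac{kd^2}{\alpha\varepsilon}+\frac{k\log(1/\delta)}{\alpha\varepsilon}\right)$$
samples from an arbitrary distribution $P$ on $\mathbb R^d$ and outputs a mixture $\hat P$ of $k$ Gaussians. With probability $1-\beta$,
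$$\mathrm{TV}(\hat P,P)\le3\,\mathrm{OPT}+\alpha,$$
where OPT is the distance from $P$ to the class of mixtures of $k$ Gaussians.

This matches all three terms of the lower bound in [AMN24]. That bound holds already for $\mathrm{OPT}=0$, for all $d\ge1$ and $k\ge2$, small $\alpha,\varepsilon$, and $\delta\le(\alpha\varepsilon/d)^{O(1)}$.

**Scope.** Theorems 1 and 3 make no running-time claim. Theorem 2 follows the usual convention of ignoring numerical precision in semidefinite programs. Its running time inherits a logarithmic dependence on condition numbers from [HKMN23].

The formal definition in [KSSU19] asks for weight error $O(\alpha/k)$. Our algorithms achieve this with $\tilde O(k^2/\alpha^2)$ further samples, by (7) below. That term also appears in their analysis, and it is necessary without privacy when one weight is near $1/2$.

### Approach and credit

We cover the data by ellipsoids in order of increasing volume, deleting points once they are covered. Each point pays for only one selection, so privacy costs no factor depending on $k$. This yields an exponentially long list of candidate Gaussians. Repeated covering then takes a square root of a likelihood-ratio bound in each round, which shortens the list to polynomial length. Finally, a reduction turns any accurate clustering algorithm into a private learner using $\tilde O(\log(1/\delta)/\varepsilon)$ runs.

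The privacy analysis of covering by one-sided privacy and subsampling is due to Ghazi et al. [GKKMS24], building on [GLMRT10]. We adapt it to an infinite, scale-free family. Finding a list and then selecting a hypothesis follows [AAL21, AMN24], and our counting argument is a form of sample compression, as in [AMN24]. Other borrowed ideas are credited where they are used.

## 2. Tools

The letters $C,c$ denote large and small absolute constants. We identify Gaussians with their densities. It suffices to achieve failure probability $O(\beta)$. Successive stages use disjoint batches of samples, so the whole algorithm is private if each stage is private given the earlier outputs.

**(F1) One Gaussian** [HKMN23, Theorem 1.4]. A private polynomial-time algorithm learns any Gaussian to TV distance $\alpha$, with probability $1-\beta$, from
$$n_0=\tilde O\big(d^2/\alpha^2+d^2/(\alpha\varepsilon)+\log(1/\delta)/\varepsilon\big)$$
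samples.

We extend it to multisets of any size. Pad with zeros to size $n_0$ if necessary, then draw $n_0$ points without replacement. Under the natural coupling, inserting a point changes at most one input entry. The resulting algorithm, $\mathsf{Learn}$, is therefore private under insertion or deletion of a point.

**(F2) Hypothesis selection** [BKSW19, AAK21]. Let $\mathcal H$ be a finite set of distributions. An $(\varepsilon,0)$-private algorithm takes $O(\log(|\mathcal H|/\beta)(\alpha^{-2}+(\alpha\varepsilon)^{-1}))$ samples from any $P$. With probability $1-\beta$ it returns a member of $\mathcal H$ within $3\min_{H\in\mathcal H}\mathrm{TV}(H,P)+\alpha$ of $P$.

**(F3) Relative VC inequality.** Take $n$ independent samples from $P$ and a class of VC dimension $v$. With probability $1-\gamma$, the number of samples in each set $A$ of the class differs from $nP(A)$ by at most
$$0.01\,nP(A)+C\big(v\log(2n)+\log(1/\gamma)\big).$$

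**(F4) Parameters and TV distance.** If $\mathrm{TV}(G,H)\le0.1$, then $\sigma_H\le2\sigma_G$ and $\|\mu_G-\mu_H\|\le\sigma_G$. This follows by projecting to one dimension. Conversely, Pinsker's inequality gives
$$\mathrm{TV}\big(N(0,I),\,N(b,(I+B)(I+B)^T)\big)\le C(\|b\|+\|B\|_F).$$

Put $q=\varepsilon/4$. To *subsample* is to keep each record independently with probability $q$.

**Lemma 4** (cf. [GKKMS24]). Consider an algorithm that subsamples and then uses only the kept records. Fix all records but one. Let $\Pi$ be the output law given that this record is dropped, and $\Pi_x$ the law given that it is kept and equals $x$. If always $\Pi_x(S)\le2\Pi(S)+\delta$, then the algorithm is private.

*Proof.* For every $x$, the probability of $S$ lies between $(1-q)\Pi(S)$ and $(1+q)\Pi(S)+\delta$. Also $(1+q)/(1-q)\le e^\varepsilon$. ∎

The next lemma is the standard fact that privacy prevents overfitting (cf. [DFH+15]).

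**Lemma 5.** Let $(X_j,\xi_j)_{j\le n}$ be i.i.d., where $\xi_j\in\{0,1\}$ is a hidden mark. Put $h(A)=\Pr[X_1\in A,\ \xi_1=1]$. Suppose a set $U$ is computed privately from $X_1,\dots,X_n$ and always satisfies $h(U)\le\eta$. Then $U$ contains a marked sample with probability at most $n(3\eta+\delta)$.

*Proof.* Let $U'$ be the output when $X_j$ is replaced by an independent copy. Then
$$\Pr[X_j\in U,\ \xi_j=1]\le e^\varepsilon\Pr[X_j\in U',\ \xi_j=1]+\delta\le3\eta+\delta.$$
Sum over $j$. ∎

## 3. The sweep

Let $\Theta$ be a countable totally ordered set. Each $\theta\in\Theta$ has a region $A_\theta\subseteq\mathbb R^d$ and a nonnegative integer score $s_\theta(Y)$ on finite multisets $Y$. Assume:

1. $s_\theta(Y)$ depends only on $Y\cap A_\theta$, and is zero if this is empty.
2. $s_\theta(Y)\le s_\theta(Y+x)\le s_\theta(Y)+1$.
3. If $|Y|\le n$, at most $Q$ indices have positive score.

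Fix $b>1$ and $\lambda\in(0,1)$. Let $p(0)=0$, and let $p(s)=\min(1,\lambda b^{s-1})$ for $s\ge1$.

The **sweep** on $Y$, where $|Y|\le n$, visits the indices with $s_\theta(Y)>0$ in increasing order. At $\theta$ it computes the score $s$ of the remaining points and selects $\theta$ with probability $p(s)$. If $\theta$ is selected, all points in $A_\theta$ are deleted. The output is the set $F$ of selected indices.

Every selection deletes a point, so $|F|\le n$. Selection is certain when the score is at least
$$\tau=1+\log_b(1/\lambda).$$
Call a run *exceptional* if it selects an index at score exactly 1.

**Lemma 6.** A run is exceptional with probability at most $Q\lambda$. If $F$ is a non-exceptional outcome on $Y+x$, then $\Pr_{Y+x}[F]\le b\Pr_Y[F]$.

*Proof.* The first claim is a union bound.

The outcome $F$ determines which points remain at each index. Let $s_\theta$ and $s'_\theta$ be the resulting scores on inputs $Y$ and $Y+x$. Then $s_\theta\le s'_\theta\le s_\theta+1$, and
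$$\Pr_Y[F]=\prod_{\theta\in F}p(s_\theta)\prod_{\theta\notin F}(1-p(s_\theta)).$$
The same formula holds for $Y+x$ with $s'$ in place of $s$.

Passing to $s'$ cannot increase a factor with $\theta\notin F$. Among $\theta\in F$, the scores can differ only at the first selected region containing $x$, since $x$ is then deleted. There $s'_\theta\ge2$, so $p(s'_\theta)\le b\,p(s_\theta)$. ∎

## 4. Private list decoding and Theorem 3

Given $\zeta\in(0,1/2)$, fix a maximal set $\mathcal N$ of Gaussians with pairwise TV distances greater than $\zeta$. It is countable by separability, and every Gaussian is within $\zeta$ of a member. Order it by $\det\Sigma$, breaking ties by a fixed enumeration.

For an invertible affine map $\phi$ and $M\ge1$, let $\mathcal N(\phi,M)$ consist of those $G\in\mathcal N$ whose image $\phi G=N(\mu,\Sigma)$ satisfies
$$\|\mu\|\le M,\qquad\|\Sigma\|\le M^2,\qquad\det\Sigma\ge M^{-2d}.$$

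**Lemma 7.** $|\mathcal N(\phi,M)|\le(CdM^2/\zeta)^{d(d+1)}$.

*Proof.* Put $\rho=c\zeta/d$. For each such $G$, let $A=\Sigma^{1/2}$ and
$$U_G=\{(A+AB,\ \mu+Ab):\text{ all entries of }B,b\text{ lie in }[-\rho,\rho]\}\subseteq\mathbb R^{d(d+1)}.$$
By (F4) and affine invariance, every $(A',\mu')\in U_G$ defines a Gaussian $N(\mu',A'A'^T)$ within $\zeta/2$ of $\phi G$. Hence the sets $U_G$ are disjoint. Each has volume $(2\rho)^{d(d+1)}(\det A)^{d+1}\ge(2\rho/M)^{d(d+1)}$, and all lie in $[-2M,2M]^{d(d+1)}$. ∎

**Proposition 8.** Let $a\in(0,1]$, $\zeta\in(0,1/2)$ and $\kappa=\log\frac{d\log(1/\delta)}{a\beta\varepsilon\zeta}$. There is a private algorithm that takes
$$n=O\left(\frac{d^2\kappa+\log(1/\delta)}{a\varepsilon}\right)$$
samples from any distribution $P$ and outputs at most $e^{O(d^2\kappa)}$ Gaussians. For each Gaussian $G^*$ with $\mathrm{TV}(P,G^*)\le1-a$, with probability $1-\beta$ some output is within $\zeta$ of $G^*$.

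*Proof.* Take a large constant in $n$, and put $\eta=\beta/n^2$. Decrease $\zeta$ and $\delta$, if necessary, so that $\zeta\le\eta/2$ and $\delta\le\beta/n$. This increases $\log(1/\zeta)$ and $\log(1/\delta)$ by $O(\log(n/\beta))=O(\kappa)$, and it ensures $\zeta\le a/8$.

*Scores.* Set $r=\sqrt{8d/a}$ and $u=a/8$. A *slab* is a set $\{y:|\langle v,y\rangle-z|\le u\}$ with $\|v\|=1$ and $z\in\mathbb R$. For $G\in\mathcal N$ define
$$\phi_G(x)=\Sigma_G^{-1/2}(x-\mu_G),\qquad A_G=\{x:\|\phi_G(x)\|\le r\},$$
$$s_G(Y)=\min_{\text{slabs }S}\big|\{x\in Y\cap A_G:\phi_G(x)\notin S\}\big|.$$
Conditions 1 and 2 of Section 3 are immediate.

*Condition 3.* Suppose $s_G(Y)>0$. Then $Z=\phi_G(Y\cap A_G)$ lies in no slab, so it affinely spans $\mathbb R^d$. Choose $z_0,\dots,z_d\in Z$ spanning a simplex of maximum volume, and let $W$ have columns $z_j-z_0$.

By Cramer's rule and maximality, every $z\in Z$ equals $z_0+Wy$ for some $y$ with $\|y\|_\infty\le1$. So for every unit vector $v$,
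$$u<\max_{z\in Z}|\langle v,z-z_0\rangle|\le\sqrt d\,\|W^Tv\|.$$
Thus $\|W^{-1}\|\le\sqrt d/u$. Hadamard's inequality gives $|\det W|\le(2r)^d$.

Let $\phi(x)=W^{-1}(\phi_G(x)-z_0)$. Then $\phi G=N(-W^{-1}z_0,\,W^{-1}W^{-T})$, so $G\in\mathcal N(\phi,2r\sqrt d/u)$. The map $\phi$ sends $d+1$ points of $Y$ to $0,e_1,\dots,e_d$. It is therefore one of at most $n^{d+1}$ maps determined by $Y$. By Lemma 7, Condition 3 holds with $\log Q=O(d^2\kappa)$, for every dataset.

*Algorithm and privacy.* Subsample, and run the sweep with $b=2$ and $\lambda=\delta/Q$. By Lemmas 4 and 6, its output $F$ is private. Return
$$\mathcal L=\bigcup_{H\in F}\mathcal N(\phi_H,4r/\eta^2).$$
Lemma 7 gives the claimed size.

*Accuracy.* Let $h=P\wedge G^*$ be the minimum of the two measures. Its mass is at least $a$. Mark a sample $x$ with probability $(dh/dP)(x)$, and let $Y^*$ consist of the kept marked samples.

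Fix $G\in\mathcal N$ within $\zeta$ of $G^*$. For every slab $S$,
$$h\big(A_G\setminus\phi_G^{-1}(S)\big)\ge a-d/r^2-u-\zeta\ge a/2.$$
Slabs have VC dimension $O(d)$. Apply (F3) to the samples together with their marks and subsampling coins. With probability $1-\beta$,
$$s_G(Y^*)\ge qna/4\ge\tau.$$

Let $U$ be the union of the regions $A_H$ with $H\in F$ and $h(A_H)<\eta$. Then $h(U)\le n\eta$. By Lemma 5, with probability $1-4\beta$ the set $U$ contains no marked sample. Assume both events.

Either a point of $Y^*$ is deleted before the sweep reaches $G$, or $G$ is selected. In both cases there is a selected $H$ with $\det\Sigma_H\le\det\Sigma_G$ whose region contains a marked sample. Hence $h(A_H)\ge\eta$, and so $G(A_H)\ge\eta-\zeta\ge\eta/2$.

Write $\phi_HG=N(\mu,\Sigma)$. We have $\det\Sigma\ge1$, and this Gaussian gives mass at least $\eta/2$ to the ball of radius $r$ about the origin. Bounding its density along its top eigenvector gives $\|\Sigma\|^{1/2}\le2r/\eta$. Chebyshev's inequality along $\mu$ gives
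$$\|\mu\|\le r+\|\Sigma\|^{1/2}\sqrt{2/\eta}\le4r/\eta^2.$$
Therefore $G\in\mathcal L$. ∎

**Proof of Theorem 3.** Fix a mixture $f=\sum_iw_iG_i$ with $\mathrm{TV}(P,f)\le\mathrm{OPT}+\alpha$. Call $i$ *visible* if $\mathrm{TV}(P,G_i)\le1-\alpha/k$.

Apply Proposition 8 with $a=\alpha/k$, $\zeta=\alpha$ and failure probability $\beta/k$. This uses $\tilde O(k(d^2+\log(1/\delta))/(\alpha\varepsilon))$ samples. With probability $1-\beta$, the list approximates every visible component within $\alpha$. Add $N(0,I)$ to the list.

Let $f'$ be $f$ with each invisible component replaced by $N(0,I)$. Since
$$P\wedge f\le P\wedge f'+\sum_{i\text{ invisible}}P\wedge G_i,$$
we have $\mathrm{TV}(P,f')\le\mathrm{OPT}+2\alpha$.

Let $\mathcal H$ consist of all mixtures of $k$ list members whose weights are multiples of $1/\lceil k/\alpha\rceil$. Some member of $\mathcal H$ is within $2\alpha$ of $f'$, and $\log|\mathcal H|=\tilde O(kd^2)$. On fresh samples, (F2) returns a mixture within $3\,\mathrm{OPT}+13\alpha$ of $P$. Rescale $\alpha$. ∎

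## 5. Shortening the list

From now on, $P$ is a Gaussian mixture with weights at least $w$. This section needs no separation.

**Proposition 9.** There is a private algorithm that takes $\tilde O((d^2+\log(1/\delta))/(\varepsilon w))$ samples and outputs $e^{O(\Lambda)}$ points. With probability $1-\beta$, every $\mu_i$ is within $O(\sqrt\Lambda\,\sigma_i)$ of an output point.

*Proof.* Let $n$ be the stated sample size, with a sufficiently large polylogarithmic factor. Put $\eta=\beta/(nk)$ and assume, decreasing $\delta$ if necessary, that $\delta\le\eta$.

On a first batch, apply Proposition 8 with $a=w$, $\zeta=\eta/2$ and failure probability $\beta/k$. Add $N(0,I)$ so that the list is nonempty. We obtain a list $\mathcal L$ of size $L$, with $\log L=\tilde O(d^2)$. With probability $1-\beta$, it contains for each $i$ some $G_i'$ within $\eta/2$ of $G_i$.

*Repeated sweeps.* Subsample a second batch of $n$ points once, obtaining $Y$. Put
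$$R=\lceil\log_2\log_2(4L)\rceil,\qquad K_r=L^{2^{-r}},\qquad f_0=\frac1L\sum_{G\in\mathcal L}G.$$
For $r=1,\dots,R$, run a sweep over $\mathcal L$ in a fixed order, starting each time from all of $Y$. Use
$$A_G=\{x:G(x)>K_rf_{r-1}(x)\},\qquad s_G(Y)=|Y\cap A_G|,\qquad b=2^{1/R},\qquad\lambda=\frac{\delta}{RL}.$$
Let $f_r$ be the pointwise maximum of $f_{r-1}$ and the densities selected in round $r$. Put $f=f_R$. Then $\int f\le1+Rn$.

The regions in each round depend only on earlier outputs. By Lemma 6, the probability that some round is exceptional is at most $\delta$. For any other sequence of outputs, inserting a point multiplies its probability by at most $b^R=2$. By Lemma 4, $f$ is private.

*Claim.* For each $G\in\mathcal L$, all but at most $r\tau$ points $x\in Y$ satisfy $G(x)\le K_rf_r(x)$.

This is clear for $r=0$. After round $r$, fewer than $\tau$ points of $A_G$ remain, since otherwise $G$ would have been selected. Consider any other point $x\in Y$ that satisfied the bound for $r-1$. If $x\notin A_G$, the new bound holds by definition. Otherwise $x\in A_H$ for some selected $H$. Since $K_{r-1}=K_r^2$,
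$$f_r(x)\ge H(x)>K_rf_{r-1}(x)\ge\frac{K_r}{K_{r-1}}G(x)=\frac{G(x)}{K_r}.$$
This proves the claim.

We have $K_R\le2$ and $R\tau=\tilde O(d^2+\log(1/\delta))$. By the choice of $n$, with probability $1-\beta$ every component contributes more than $R\tau$ points to $Y$. Then $E_i=\{x:G_i'(x)\le2f(x)\}$ contains a sample from component $i$.

Apply Lemma 5, marking the samples from component $i$. Take $U=E_i$ if $G_i(E_i)<\eta$, and $U=\emptyset$ otherwise. It follows that, with probability $1-O(\beta)$, we have $G_i(E_i)\ge\eta$ for all $i$. Call $G\in\mathcal L$ *supported* if
$$G(\{x:G(x)\le2f(x)\})\ge\eta/2.$$
Then every $G_i'$ is supported.

*Pruning.* Put $J=\lceil16(1+Rn)/\eta\rceil$ and $\ell=\sqrt{2\log(4J/\eta)}=O(\sqrt\Lambda)$. Scan the supported Gaussians in order of increasing $\sigma_G$. Retain $G$ if
$$\|\mu_G-\mu_H\|>\ell(\sigma_G+\sigma_H)$$
for every previously retained $H$. Output the retained means. Each $G_i'$ has a retained mean within $2\ell\sigma_{G_i'}$ of its own, so (F4) gives the required accuracy.

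Suppose that $J$ Gaussians have been retained. For two of them, let $v_{GH}$ be the unit vector from $\mu_G$ towards $\mu_H$. Define
$$D_G=\{x:\langle x-\mu_G,v_{GH}\rangle\le\ell\sigma_G\text{ for each of the other }J-1\text{ Gaussians }H\}.$$
These sets are disjoint, and $G(D_G^c)\le Je^{-\ell^2/2}=\eta/4$. Since $G$ is supported, $\int_{D_G}f\ge\eta/8$. Hence $J\eta/8\le1+Rn$, a contradiction. So fewer than $J=e^{O(\Lambda)}$ points are output. ∎

## 6. From a short list to a classifier

This section and the next involve no privacy. A **$\gamma$-classifier** is a map $g:\mathbb R^d\to[k]$ such that, for some permutation $\pi$, we have $G_i(\{g\ne\pi(i)\})\le\gamma$ for all $i$.

Given a finite list with at least two distinct points, let $V$ be the set of unit vectors along their differences. Define
$$\|y\|_V=\max_{v\in V}|\langle v,y\rangle|,\qquad B(x,\rho)=\{y:\|y-x\|_V\le\rho\}.$$
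This seminorm is at most the Euclidean norm, with equality on differences of list points. Projecting onto differences of candidates is familiar from list decoding [DKS18]. We combine it with the secluded balls of [KSSU19].

**Lemma 10.** If $G$ is Gaussian, $\rho>0$ and $G(B(x,\rho))\le0.95$, then
$$G\big(B(x,4\rho)\setminus B(x,\rho)\big)\ge c\,G(B(x,\rho)).$$

*Proof.* Write $B=B(x,\rho)$. Let $v\in V$ attain $s^2=\max_{v\in V}v^T\Sigma v$, where $\Sigma$ is the covariance of $G$. Note that $\|y\|_V\le s\|\Sigma^{-1/2}y\|$ for all $y$.

If $\rho\le s$, take $y=3\rho\Sigma v/s^2$. Then $\|y\|_V=3\rho$ and $\|\Sigma^{-1/2}y\|\le3$. Both $B+y$ and $B-y$ lie in the annulus. Integrate the pointwise inequality $G(z+y)+G(z-y)\ge2e^{-9/2}G(z)$ over $z\in B$.

If $\rho>s$, then $B(x,2\rho)$ contains the Mahalanobis 1-neighbourhood of $B$. Write $G(B)=\Phi(z)$, where $\Phi$ is the standard normal distribution function. Gaussian isoperimetry gives $G(B(x,2\rho))\ge\Phi(z+1)$. By log-concavity, $\Phi(z+1)/\Phi(z)$ is decreasing, so it is at least $1+c$ when $\Phi(z)\le0.95$. ∎

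**Proposition 11.** Suppose we are given a list of at most $J$ points and $\gamma\in(0,1/2)$. Put
$$m=\lceil Cw^{-1}\log(J/(w\gamma))\rceil,\qquad\ell=\sqrt{2\log(2J^2m/\gamma)}.$$
Suppose there are numbers $r_i\ge\ell\sigma_i$ such that each $\mu_i$ is within $r_i$ of a list point and $\|\mu_i-\mu_j\|\ge20(r_i+r_j)$ for $i\neq j$. Then a polynomial-time algorithm, which need not know the $r_i$, computes a $\gamma$-classifier from $m$ fresh samples with probability $1-O(\gamma)$.

*Proof.* Assume $k\ge2$, since otherwise the claim is trivial. Let $s_i^2=\max_{v\in V}v^T\Sigma_iv\le\sigma_i^2$. Passing through the nearby list points gives
$$\|\mu_i-\mu_j\|_V\ge\|\mu_i-\mu_j\|-2(r_i+r_j)\ge18\ell(s_i+s_j).\tag{2}$$
A union bound over $V$ gives $G_i(B(\mu_i,\ell s_i))\ge1-\gamma/m$.

Let $S_i$ be the samples from component $i$. With probability $1-O(\gamma)$, the following hold for all $i$.

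* **(a)** $|S_i|\ge wm/2$ and $S_i\subseteq B(\mu_i,\ell s_i)$.
* **(b)** The bound (F3) holds for $S_i$ on all sets $\{y:\|y-x\|_V\in I\}$ and $\{y:\langle v,y\rangle\in I\}$, where $x\in S_i$, $v\in V$ and $I$ is an interval. The additive error is $O(\log(Jm/\gamma))$.
* **(c)** $\sum_{x\in S_i}\langle v,x-\mu_i\rangle^2\le2s_i^2|S_i|$ for all $v\in V$.

For (b), condition on $x$, use that intervals have VC dimension 2, and take a union bound. By the choice of $C$, the additive error is an arbitrarily small constant multiple of $wm$. Items (a) and (c) follow from Chernoff and chi-squared tail bounds.

Call a set of at least $wm/2$ samples *secluded* if it equals both the set of samples in $B(x,\rho)$ and the set of samples in $B(x,4\rho)$. Here $x$ ranges over samples and $\rho$ over positive $V$-distances between samples.

Distances within $S_i$ are at most $2\ell s_i$. By (2), distances from $S_i$ to other samples exceed $17\ell s_i$. So $S_i$ is secluded, and every secluded set $T$ centred in $S_i$ either contains $S_i$ or is contained in it.

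Suppose $T\subseteq S_i$. By (b), $|S_i|\,G_i(B(x,\rho))\ge wm/4$. If $G_i(B(x,\rho))\le0.95$, then Lemma 10 and (b) put a sample in the annulus, a contradiction. So the ball has mass above $0.95$, and (b) gives $|T|\ge0.9|S_i|$.

The algorithm takes a maximal disjoint family of inclusion-minimal secluded sets. By the above, this family consists of exactly one $T_i\subseteq S_i$ for each $i$, with $|T_i|\ge0.9|S_i|$.

Let $\hat s_i^2$ be the largest empirical variance of $T_i$ along a direction in $V$. By (c), $\hat s_i\le2s_i$. Along the direction attaining $s_i$, every interval of length $s_i$ has probability below $0.4$. By (b), it contains at most half of $S_i$. So at least $0.4|S_i|$ points of $T_i$ deviate from their empirical mean by at least $s_i/2$ in this direction. Hence $\hat s_i\ge s_i/4$.

Pick any $x_i\in T_i$. Then
$$B(\mu_i,\ell s_i)\subseteq B(x_i,8\ell\hat s_i)\subseteq B(\mu_i,17\ell s_i).$$
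By (2), the middle balls are disjoint. Label each point by the middle ball containing it, and arbitrarily if there is none. This is a $\gamma$-classifier. ∎

## 7. A short list in polynomial time

We use sum-of-squares moment certificates [HL18, KSS18] and the rounding idea of [KKK19, RY20]. We include the proof because we need these particular exponents.

**Proposition 12.** Fix $t\ge1$. A polynomial-time algorithm takes $m=(d^t/w)\cdot\log^{O_t(1)}(4d/(w\gamma))$ samples and outputs $m^{O(1)}$ points. With probability $1-O(\gamma)$, every $\mu_i$ is within $O_t(\sigma_iw_i^{-1/(2t)})$ of an output point.

*Proof.* Let the samples be $x_1,\dots,x_m$. Fix $i$, let $S$ index the samples from $G_i$, and put $M=|S|$. Each probabilistic statement below holds with probability $1-\gamma/k$. First, $M\ge w_im/2$.

*A certificate.* Let $\psi(z)$ be the vector of orthonormal Hermite polynomials of degree at most $t$, so that $\mathbb E\psi\psi^T=I$ under $N(0,I)$. The whitened samples $z_j$, $j\in S$, have all coordinates $O(\sqrt{\log(dm/\gamma)})$. On that range, $\|\psi\|^2\le U$ for some $U=O_t((d\log(dm/\gamma))^t)$.

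We use the matrix Chernoff bound [Tro12]: the average of $M$ independent positive semidefinite $D\times D$ matrices, each with norm at most $U$ and mean at most $I$, is at most $2I$ except with probability $De^{-M/(3U)}$. Applied to the truncated vectors, it gives
$$\frac1M\sum_{j\in S}\psi(z_j)\psi(z_j)^T\preceq2I.$$
So the empirical second-moment matrix of $(x_j-\mu_i)^{\otimes t}$ is at most twice its expectation. Consequently
$$2(2t-1)!!\,(v^T\Sigma_iv)^t-\frac1M\sum_{j\in S}\langle x_j-\mu_i,v\rangle^{2t}$$
is a sum of squares in $v$. For $\sigma\ge\sigma_i$, so is $(\sigma^2\|v\|^2)^t-(v^T\Sigma_iv)^t$. With $K=2(2t-1)!!\,\sigma^{2t}$, we conclude that
$$K\|v\|^{2t}-\frac1M\sum_{j\in S}\langle x_j-\mu_i,v\rangle^{2t}\quad\text{is a sum of squares.}\tag{3}$$

The diameter of $\{x_j:j\in S\}$ lies in $[\sigma_i,m\sigma_i]$. Hence one of the numbers $2^{-l}\|x_j-x_{j'}\|$, with $0\le l\le\log_2m$, lies in $[\sigma_i,2\sigma_i]$. The algorithm tries all these values of $\sigma$ and all $M\in[m]$. We analyse a correct guess.

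*The program.* Introduce variables $a_1,\dots,a_m$, $\nu\in\mathbb R^d$ and $B\in\mathbb R^{d^t\times d^t}$. Impose $a_j^2=a_j$, $\sum_ja_j=M$, and, coefficient by coefficient in $v$,
$$K\|v\|^{2t}-\frac1M\sum_{j=1}^ma_j\langle x_j-\nu,v\rangle^{2t}=\|Bv^{\otimes t}\|^2.\tag{4}$$
A *pseudo-expectation* $\tilde{\mathbb E}$ is a linear functional on polynomials of degree at most $8t$. It maps 1 to 1, is nonnegative on squares, and vanishes on multiples of the constraints.

By semidefinite programming, find one that minimizes $\|p\|^2$, where $p_j=\tilde{\mathbb E}a_j$. Output $\tilde{\mathbb E}[a_j\nu]/p_j$ for every $j$ with $p_j>0$.

*Analysis.* By (3), the assignment $a=\mathbf 1_S$, $\nu=\mu_i$ extends to a feasible solution. Optimality over a convex set gives $\langle p,\mathbf 1_S-p\rangle\ge0$. Thus
$$\sum_{j\in S}p_j\ge\|p\|^2\ge M^2/m.\tag{5}$$

Put $u=\nu-\mu_i$ and $\omega=M^{-1}\sum_{j\in S}a_j$. Write $f\preceq g$ when $g-f$ is a sum of squares modulo the constraints. We use three facts:

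* Both $a_j$ and $1-a_j$ are squares modulo the constraints.
* The nonnegative binary form $2^{2t-1}(y^{2t}+z^{2t})-(y-z)^{2t}$ is a sum of squares.
* $\|u\|^2=\langle x_j-\mu_i,u\rangle-\langle x_j-\nu,u\rangle$.

Together with (3) and (4) at $v=u$, they give
$$\omega\|u\|^{4t}\preceq\frac{2^{2t-1}}M\left(\sum_{j\in S}\langle x_j-\mu_i,u\rangle^{2t}+\sum_{j=1}^ma_j\langle x_j-\nu,u\rangle^{2t}\right)\preceq4^tK\|u\|^{2t}.$$
Multiply by $\omega$, which keeps all degrees at most $4t+4\le8t$. For $Z=\omega\|u\|^{2t}$ we obtain
$$(\tilde{\mathbb E}Z)^2\le\tilde{\mathbb E}[Z^2]\le4^tK\,\tilde{\mathbb E}Z,\qquad\text{so}\qquad\tilde{\mathbb E}Z\le4^tK.\tag{6}$$
By (5) and (6), some $j\in S$ has $p_j>0$ and
$$\tilde{\mathbb E}[a_j\|u\|^{2t}]/p_j\le4^tKm/M\le2\cdot4^tK/w_i.$$

The functional $\mathbb E_jf=\tilde{\mathbb E}[a_jf]/p_j$ is normalized and nonnegative on squares of degree at most $2t$. For a unit vector $e$, the polynomial $\|u\|^{2t}-\langle e,u\rangle^{2t}$ is a sum of squares. So is the difference between $y^{2t}$ and any of its tangent lines. Therefore $\|\mathbb E_ju\|^{2t}\le\mathbb E_j\|u\|^{2t}$. The output $\mathbb E_j\nu$ is thus within $O_t(\sigma_iw_i^{-1/(2t)})$ of $\mu_i$. ∎

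## 8. From classifiers to private learning

The next reduction is a form of subsample-and-aggregate [NRS07]. The non-private runs only have to agree on a partition, which is never released. This is why their number is only polylogarithmic in $d$ and $k$.

**Proposition 13.** There is an absolute constant $C_0$ such that the following holds with $\gamma=e^{-C_0\Lambda}$. Suppose $P$ satisfies (1), and a non-private algorithm computes a $\gamma$-classifier from $m$ samples with probability $1-O(\gamma)$. Then $P$ can be privately $\alpha$-learned with probability $1-\beta$ from
$$\tilde O\big(N^*+m\log(1/\delta)/\varepsilon\big)$$
samples. The reduction runs in polynomial time, and its privacy requires no assumption on the classifiers.

*Proof.* **Stage 1: constant accuracy.** Use $\mathsf{Learn}$ with accuracy $0.1$, privacy parameters $(\log2,\delta)$ and failure probability $\beta^2/k$. Let $n_0=\tilde O(d^2+\log(1/\delta))$ be its sample size.

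Form $T=1+\lceil q^{-1}\log(10/\delta)\rceil$ blocks of $m$ samples each. Take $n_1=\tilde O(n_0/(qw))$ further single samples. Treat each block and each single sample as one record, and proceed as follows.

1. Subsample the records. Let $Y$ be the kept single samples.
2. Compute a map $\mathbb R^d\to[k]$ from each kept block, using a constant map if the non-private algorithm fails to return one.
3. Output $\bot$ if no block is kept, if two maps induce different unlabelled partitions of $Y$, or if an independent fair coin lands heads.
4. Otherwise, pad the common partition with empty parts to $k$ parts. Run $\mathsf{Learn}$ on each part, and output the results in random order.

*Privacy.* We verify the hypothesis of Lemma 4. The coin gives $\Pi(\bot)\ge1/2$, so $\Pi_x(\bot)\le2\Pi(\bot)$. It remains to consider events $S$ not containing $\bot$. Condition on which other records are kept, and on the coins of the non-private algorithm.

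Suppose the distinguished record is a single sample. If the maps agree on $Y+x$, then they agree on $Y$, and the two padded partitions differ by inserting $x$ into one part. If they do not agree on $Y+x$, the output is $\bot$. Privacy of $\mathsf{Learn}$ gives $\Pi_x(S)\le2\Pi(S)+\delta$.

Suppose the distinguished record is a block. If some other block is kept, adding this one either leaves the output unchanged or changes it to $\bot$. No other block is kept with probability $(1-q)^{T-1}\le\delta$. Averaging gives $\Pi_x(S)\le\Pi(S)+\delta$.

Replacing one sample changes one record, so the stage is private.

*Accuracy.* For large $C_0$ we have $Tn_1\gamma\le\beta^2$. Except with probability $O(\beta^2)$, the following all hold:

* Every map partitions the single samples correctly.
* Every component has at least $n_0$ points in $Y$.
* $\mathsf{Learn}$ succeeds on each true part.

The output is then accurate unless the coin lands heads or no block is kept, which has probability at most $0.6$. Repeat the stage $O(\log(1/\beta))$ times on fresh data and take the first output other than $\bot$. By (F4), with probability $1-O(\beta)$ we obtain estimates satisfying
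$$\|\hat\mu_i-\mu_i\|\le\sigma_i,\qquad\sigma_i/2\le\hat\sigma_i\le2\sigma_i.$$

**Stage 2: full accuracy.** If $k=1$, run $\mathsf{Learn}$ on fresh data. Otherwise, define $\|\cdot\|_V$ from the points $\hat\mu_i$. Take $n_2=\tilde O(N^*)$ fresh samples, and put $\ell=\sqrt{2\log(2k^2n_2/\beta)}=O(\sqrt\Lambda)$.

With probability $1-\beta$, for all $i$, every sample from $G_i$ lies in
$$B(\mu_i,\ell\sigma_i)\subseteq B(\hat\mu_i,4\ell\hat\sigma_i).$$
The balls on the right are disjoint by (1), since $\|\hat\mu_i-\hat\mu_j\|_V=\|\hat\mu_i-\hat\mu_j\|$.

Assign each sample to the first of these balls that contains it, discarding it if there is none. On each part, run $\mathsf{Learn}$ with accuracy $\alpha$, failure probability $\beta/k$ and privacy parameters $(\varepsilon/4,\delta/4)$. Also release the size of each part plus Laplace noise of scale $4/\varepsilon$. A replacement is one deletion and one insertion, so this stage is private.

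With probability $1-O(\beta)$, the parts are the true clusters, each has at least $wn_2/2$ points, and every Gaussian is learned within $\alpha$. Divide the noisy sizes by $n_2$, and shift them by a common amount so that they sum to one. Bernstein and Laplace tail bounds give
$$|\hat w_i-w_i|=O\left(\sqrt{\frac{w_i\log(k/\beta)}{n_2}}+\frac{\log(k/\beta)}{\varepsilon n_2}\right)\le\alpha w_i.\tag{7}$$
This completes the proof. ∎

**Proof of Theorem 1.** On one batch, obtain the private list of Proposition 9. It has $e^{O(\Lambda)}$ points. Take $\gamma=e^{-C_0\Lambda}$. If the constant in (1) is large enough, then with probability $1-\beta$ the hypotheses of Proposition 11 hold with $r_i=O(\sqrt\Lambda\,\sigma_i)$. Given the list, Proposition 11 is therefore a non-private classifier algorithm using only $m=O(\Lambda/w)$ samples. Apply Proposition 13 on fresh data. The total sample size is $\tilde O(N^*)$. ∎

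**Proof of Theorem 2.** Run Proposition 12 and then, on fresh samples, Proposition 11 with
$$r_i=O_t\big(\sigma_i(w_i^{-1/(2t)}+\sqrt\Lambda)\big).$$
This is a polynomial-time non-private classifier algorithm using $m=\tilde O_t(d^t/w)$ samples. Apply Proposition 13. ∎

## 9. Optimality of $N^*$

Let $\alpha,\varepsilon$ be below a small constant, and let $\delta\le(\alpha\varepsilon/d)^C$. The following lower bounds are known for privately learning one Gaussian to TV distance $\alpha$ with constant success probability:

* $\tilde\Omega(d^2/\alpha^2)$ samples, even without privacy [ABH+20].
* $\tilde\Omega(d^2/(\alpha\varepsilon))$ samples [KMS22]; see also [AMN24].
* $\Omega(\log(1/\delta)/\varepsilon)$ samples [KV18].

Each holds on a family with bounded means and covariances, where the bound may depend on the parameters.

Fix such a family, $k\ge2$ and $w\le1/k$. Suppose a private algorithm $\alpha$-learns separated mixtures from $n$ samples with probability $0.99$. Give the unknown Gaussian weight $w$. Add $k-1$ known components of equal weight, placed far enough away to meet the required separation for the whole family.

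Simulate $n$ mixture samples, using a new real sample whenever the unknown component is drawn. Abort if more than $100wn$ real samples are needed, which has probability at most $0.01$. Return the estimated component whose mean is nearest the origin. By (F4), this identifies the estimate of the unknown Gaussian. Each real sample is used at most once, so the resulting learner is private.

Hence $100wn$ satisfies all three lower bounds, and $n=\tilde\Omega(N^*)$.
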